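\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bn}{\mathbf n}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}

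\title{A Sharp Stability Estimate for the Gross-Pitaevskii Limit\\ with Arbitrary Many-Body Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ bosons in $\R^3$ in the Gross-Pitaevskii regime, started from an arbitrary wave function with mean energy at most $DN$. If a fraction $\alpha$ of the particles lies outside an orbital $\ph\in H^1(\R^3)$, we show that the reduced densities follow the Gross-Pitaevskii evolution of $\ph$ up to an error $C\sqrt{D(\alpha+1/N)}$ in trace norm. The dependence on $\alpha$ is optimal. The initial state need not carry any correlation structure, have the Gross-Pitaevskii energy, or be close to a product or quasi-free state. Any number of excitations is allowed, and $D$ may grow almost like $N$. The bound holds for $|t|\le\exp(c\sqrt{N/D})$, and for all times if the interaction is monotone or if $\ph$ has mild decay. The proof replaces the usual energy estimate by an interaction Morawetz estimate for the fluctuation dynamics.
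\end{abstract}

\section{Introduction and main results}

The Gross-Pitaevskii equation is the standard description of a Bose-Einstein condensate released from a trap. A real sample is neither a perfect condensate nor a ground state. Some of its particles are excited, and they may carry as much energy as the condensate, or more. One would like to bound the error of the Gross-Pitaevskii description using only the condensate fraction and the energy per particle, with no further knowledge of the many-body state. This paper proves such a bound.

\bigskip

{\it The model.} Let $V\ge0$ be even, with $\la x\ra^3V\in L^2(\R^3)$, where $\la x\ra=(1+|x|^2)^{1/2}$. In particular $\la x\ra V\in L^1\cap L^2$. We call $V$ {\it monotone} if it is radial and non-increasing. On $L^2_s(\R^{3N})$ we consider
\[ H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}V_N(x_i-x_j),\qquad V_N(x)=N^2V(Nx). \]
Let $f$ be the zero energy scattering solution and $a_0$ the scattering length:
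\begin{equation}\label{eq:f}
1-f=\frac1{8\pi|x|}*(Vf),\qquad 0\le f\le1,\qquad 8\pi a_0=\int Vf .
\end{equation}
For a normalized $\psi_N$, let $\gamma^{(k)}_{N,t}$ be the $k$-particle reduced density of $\psi_{N,t}=e^{-iH_Nt}\psi_N$, with trace one. For a normalized $\ph\in H^1(\R^3)$, let $\ph_t$ solve
\begin{equation}\label{eq:GP}
i\partial_t\ph_t=-\Delta\ph_t+8\pi a_0|\ph_t|^2\ph_t,\qquad\ph_0=\ph .
\end{equation}
The depletion is $\alpha_{N,t}=1-\la\ph_t,\gamma^{(1)}_{N,t}\ph_t\ra$, and we write $\alpha_N=\alpha_{N,0}$.

\bigskip

{\it Convergence without a rate.} Erd\H os, Schlein and Yau \cite{ESY1,ESY2} proved, for regular radial $V$, that
\begin{equation}\label{eq:ESY}
\la\psi_N,H_N\psi_N\ra\le DN\qquad\text{and}\qquad\alpha_N\to0
\end{equation}
imply $\gamma^{(1)}_{N,t}\to|\ph_t\ra\la\ph_t|$ at each fixed time. Their argument uses compactness and yields no rate.

\bigskip

{\it Rates for prepared data.} The quantitative results require more than \eqref{eq:ESY}. Pickl \cite{P} assumes that the difference $b_N$ between the energy per particle and the Gross-Pitaevskii energy of $\ph$ tends to zero. Benedikter, de Oliveira and Schlein \cite{BOS} obtained the trace norm bound $CN^{-1/2}\exp(c\exp(c|t|))$ for $\ph\in H^4$. Their initial data are Fock space vectors $W(\sqrt N\ph)T(k_0)\psi$, where a Bogoliubov transformation $T(k_0)$ inserts the short-range correlations and $\psi$ has particle number and energy of order one. For $N$-particle data, Brennecke and Schlein \cite{BS} bounded $\alpha_{N,t}$ by the same double exponential times the sum of the initial condensation error, $b_N$ and $1/N$. A shorter proof, valid for compactly supported $V\in L^1$, is in \cite{BK}. For correlated data there are also a norm approximation \cite{COS} and bounds on higher moments \cite{CZW}.

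Under \eqref{eq:ESY} alone, $b_N$ is in general of order one and these estimates give no information. This is already so for $\psi_N=\ph^{\otimes N}$, for which the formation of correlations was studied in \cite{EMS}. The first remark after Theorem 1.1 of \cite{BOS} asks whether the rate $N^{-1/2}$, or any rate, holds without prepared correlations. For less singular scalings, estimates that are uniform in time can be found in \cite{CH,DL,NRS}.

\bigskip

{\it The Morawetz approach.} The number of excitations grows at a rate governed by their interaction energy. In \cite{BOS,BS,BK} this is bounded, at each time, by the total excitation energy, and this is how $b_N$ enters. We bound only its time integral. Roughly speaking, for $n$ excitations with energy $E$ an interaction Morawetz inequality bounds this integral by $n\sqrt{nE}/N$. This is $O(n)$ whenever $nE\le N^2$, which leaves room for very large $E$.

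Positive commutators for repulsive $N$-body systems go back to Lavine \cite{L}, and the interaction Morawetz inequality to \cite{CKSTT}. Versions for many bosons and for the Hartree-Fock-Bogoliubov system are in \cite{GMa,CGMZ}. We apply the inequality to the excitations rather than to the whole gas. We also need an elliptic estimate for pairs of excitations, because the contribution of a general $V\ge0$ to the commutator has no sign. The fluctuation dynamics is built as in \cite{RS,BOS}, with a kernel solving a Schr\"odinger equation in the spirit of \cite{GM}. Energy cutoffs were used in \cite{ESY1}, weighted counting of excitations in \cite{P}, and negative powers of the number operator, to pass from coherent to factorized states, in \cite{CLS}.

\bigskip

{\it The main theorem.} Unless stated otherwise, the constants $C,c>0$ depend only on upper bounds for $\|\la x\ra^3V\|_2$ and $\|\ph\|_{H^1}$. We always take $N\ge2$, and we set $\tau(R)=\int_{|x|>R}|\ph|^2$.

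\begin{thm}\label{thm:main}
Let $1\le D\le N/(\log N)^3$ and $R=\exp(c\sqrt{N/D})$. For every normalized $\psi_N\in L^2_s(\R^{3N})$ with $\la\psi_N,H_N\psi_N\ra\le DN$, every $k\le N$ and every $t\in\R$,
\begin{equation}\label{eq:main}
\tr\Big|\gamma^{(k)}_{N,t}-|\ph_t\ra\la\ph_t|^{\otimes k}\Big|\le C_k\sqrt D\,\Big(\alpha_N+\frac1N+\tau(R)\Big)^{1/2}.
\end{equation}
The term $\tau(R)$ can be omitted if $|t|\le R$, and for all $t$ if $V$ is monotone.
\end{thm}

In the setting of \cite{BOS}, whose notation is recalled in Section \ref{sec:fock}, this gives the following.

\begin{cor}\label{cor:fock}
Let $\psi\in\cF$ be normalized, with $\la\psi,\cN\psi\ra\le D$ and $\la\psi,\cH_N\psi\ra\le DN$. The one-particle reduced density of $e^{-i\cH_Nt}W(\sqrt N\ph)\psi$ satisfies
\[ \tr\Big|\Gamma^{(1)}_{N,t}-|\ph_t\ra\la\ph_t|\Big|\le C_DN^{-1/2}\qquad\text{for }|t|\le e^{c\sqrt N}. \]
The bound holds for all $t\in\R$ if $V$ is monotone, or if $\log(2+|x|)\ph\in L^2$ (the constant then depends also on this norm).
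\end{cor}

If the energy is bounded in the spectral sense, the depletion obeys a linear estimate.

\begin{thm}\label{thm:depl}
Let $\ph\in H^3(\R^3)$ and $1\le D\le cN/\log N$, with constants now depending on $\|\ph\|_{H^3}$. For every normalized $\psi_N\in L^2_s(\R^{3N})$,
\[ \alpha_{N,t}\le CD\Big(\alpha_N+\frac1N\Big)+C\,\|\mathbf 1(H_N>DN)\psi_N\|^2 \]
for $|t|\le e^{cN/D}$, and for all $t\in\R$ if $V$ is monotone.
\end{thm}

{\it Remarks.}
\begin{itemize}
\item[(i)] Theorem \ref{thm:main} gives a rate, uniformly in time, under the hypotheses \eqref{eq:ESY} alone. The power of $\alpha_N$ is optimal: for $\psi_N=\wt\ph^{\otimes N}$, $k=1$ and $t=0$, the left side of \eqref{eq:main} equals $2\sqrt{\alpha_N}$. Likewise, $\psi=W(g)\Omega$ with $0\ne g\in H^1$, $g\perp\ph$, shows that Corollary \ref{cor:fock} is sharp. Special data, such as $\ph^{\otimes N}$, may converge faster.
\item[(ii)] Corollary \ref{cor:fock} contains Theorem 1.1 of \cite{BOS}. The potentials considered there, $V\in L^1\cap L^3$ with the weight $1+|x|^6$, satisfy our assumption. Their vector $T(k_0)\psi$ has $O(1)$ particles and energy $O(N)$, by \cite[Sections 4 and 6]{BOS}, and for large $N$ their bound is trivial when $|t|>e^{c\sqrt N}$. The choices $\psi=\Omega$ and $\psi_N=\ph^{\otimes N}$ answer the question recalled above. Theorem \ref{thm:main} also gives the rate $N^{-1/2}$ for higher densities and for $N$-particle data with $\alpha_N=O(1/N)$, where \cite{BOS} has $N^{-1/4}$.
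\item[(iii)] The energy per particle may diverge. If $\alpha_N=O(1/N)$, the Gross-Pitaevskii equation remains valid up to total energy $N^2/(\log N)^3$.
\item[(iv)] We do not know whether the factor $\sqrt D$ can be removed. Taking $\psi_N=\wt\ph^{\otimes N}$ and $N\to\infty$, its removal would show that the flow of \eqref{eq:GP} is $L^2$-Lipschitz at $\ph$, modulo phases, with no bound on the perturbation in $H^{1/2}$. This would be a supercritical stability statement for \eqref{eq:GP} itself. We also do not know whether $\tau(R)$ is needed for non-monotone $V$.
\end{itemize}

\section{Operators on the Fock space}\label{sec:fock}

Let $\cF=\bigoplus_{n\ge0}\cF_n$, with $\cF_n=L^2_s(\R^{3n})$ and vacuum $\Omega$. We use the creation and annihilation operators $a^*(g)=\int g(x)a_x^*dx$ and $a(g)=a^*(g)^*$, and write $a^\sharp$ for either. With $d\Gamma$ denoting second quantization, we set $\cN=d\Gamma(1)$, $\cK=d\Gamma(-\Delta)$ and
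\[ \cH_N=\cK+\cV,\qquad\cV=\frac12\int dxdy\,V_N(x-y)a_x^*a_y^*a_ya_x,\qquad I_x=d\Gamma(V_N(x-\cdot)). \]
The one-particle reduced density of $\Psi\in\cF$ has the kernel $\la\Psi,a_y^*a_x\Psi\ra/\la\Psi,\cN\Psi\ra$. For a one-particle operator $A>0$ we have
\begin{equation}\label{eq:a}
\|a(g)\eta\|\le\|A^{-1/2}g\|_2\|d\Gamma(A)^{1/2}\eta\|,\qquad\|a^*(g)\eta\|^2=\|a(g)\eta\|^2+\|g\|_2^2\|\eta\|^2 .
\end{equation}
In integrals over $x$ and $y$, weights such as $V_N$ are evaluated at $r=x-y$. Thus $\int\upsilon\|v\|^2$ means $\int dxdy\,\upsilon(x-y)\|v(x,y)\|^2$. We write $\nabla v=(\nabla_xv,\nabla_yv)$, and $aa\eta$ for the function $(x,y)\mapsto a_xa_y\eta$. The notation $A\simeq B$ means $cB\le A\le CB$.

The Weyl operator $W(g)=\exp(a^*(g)-a(g))$ satisfies $W(g)^*a_xW(g)=a_x+g(x)$. For a symmetric kernel $k\in L^2(\R^6)$ let
\[ T(k)=e^{B(k)},\qquad B(k)=\frac12\int dxdy\,k(x,y)a_x^*a_y^*-\text{h.c.} \]
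Identify kernels with operators and write $h_x=h(\cdot,x)$. By \cite[Section 2]{BOS},
\begin{equation}\label{eq:bog}
T(k)^*a_xT(k)=a_x+a(p_x)+a^*(s_x),\qquad p=\sum_{n\ge1}\frac{(k\bar k)^n}{(2n)!},\quad s=\sum_{n\ge0}\frac{(k\bar k)^nk}{(2n+1)!}.
\end{equation}

An $N$-particle state is far from any coherent state. Nevertheless, negative powers of $\cN$ detect its excitations with no loss. The next lemma is proved in Appendix \ref{app:N}.

\begin{lem}\label{lem:transfer}
Let $\|\ph\|_2=1$, $\cN_+=d\Gamma(1-|\ph\ra\la\ph|)$ and $1\le m\le3N$. Suppose $\|k\|_2\le C$ and $N\|u-\ph\|_2^2\le Cm$. Then, for $\Psi\in\cF_N$ and $\xi=T(k)^*W(\sqrt Nu)^*\Psi$,
\[ \la\xi,(\cN+m)^{-3/2}\xi\ra\simeq N^{-1/2}\la\Psi,(\cN_++m)^{-1}\Psi\ra . \]
\end{lem}

\section{Construction of the fluctuation dynamics}\label{sec:constr}

Let $\mathsf S^j=L^\infty_tH^j\cap L^2_tW^{j,6}$, with $t$ ranging over $\R$. The following facts are standard; see Appendix \ref{app:GP}.

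\begin{prop}\label{prop:GP}
We have $\|\ph_t\|_{\mathsf S^1}\le C$, and hence $\int\|\ph_t\|_\infty^2dt\le C$. Moreover,
\[ \|\ph_t\|_{\mathsf S^3}\le C\|\ph\|_{H^3},\qquad\|(x+2it\nabla)\ph_t\|_{\mathsf S^0}\le C\|x\ph\|_2 . \]
If $\ph'_t$ solves \eqref{eq:GP} with scattering length $0\le a_0'\le C$ and $\|\ph'\|_{H^1}\le C$, then
\begin{equation}\label{eq:lip}
\sup_t\|\ph_t-\ph'_t\|_2\le C\big(\|\ph-\ph'\|_2+|a_0-a_0'|\big).
\end{equation}
\end{prop}

Fix a parameter $1\le P\le N$ and put
\[ E=PN,\qquad M=N/P,\qquad\rho=1+\cN/M,\qquad\Theta=(1+\cK/E)^{1/2}. \]
The energy will be cut off at the scale $E$, and the number of excitations at the scale $M$. Note that $EM=N^2$, $P^2M=E$ and $P^2\le E\le N^2$. Let $\delta\in(0,1)$ be the small constant fixed in Theorem \ref{thm:L}(iv), and assume $M\ge\delta^{-1}$. We treat two cases together:
\begin{itemize}
\item[(A)] $u_t=P^3\varsigma(P\,\cdot)*\ph_t$, for a fixed $\varsigma\in C_c^\infty$ with $\int\varsigma=1$, and $m=\delta^{-1}+N/P^2$;
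\item[(B)] $u_t=\ph_t$ and $m=\delta^{-1}$, with constants depending on $\|\ph\|_{H^3}$.
\end{itemize}
In both cases $m\le2M$. We often drop the subscript $t$. Until the last step of the proof of Theorem \ref{thm:N} we assume that $V\in C_c^\infty$ and that $\ph$ is a Schwartz function. All vectors then lie in the domain of every power of $\cK+\cN$, which justifies the computations. No constant depends on this assumption.

Let $f_N=f(N\cdot)$, $U_N=NV_Nf_N$ and $\omega=\frac{e^{-|x|}}{8\pi|x|}*U_N$. Set
\[ Z_t(x,y)=Nf_N(x-y)u_t(x)u_t(y), \]
and define the symmetric kernel $k_t$ by
\begin{equation}\label{eq:k}
(i\partial_t+\Delta_x+\Delta_y)k_t=V_NZ_t,\qquad k_0(x,y)=-\omega(x-y)u_0(x)u_0(y).
\end{equation}
Let $p,s$ be as in \eqref{eq:bog}, and put $\zeta=s+Nu\otimes u-Z$ and $F=(i\partial_t+\Delta)u$. Derivatives of the kernels are measured in the norm
\[ [g]=E^{-1/2}\|g\|_2+\big\|(P^2-\Delta)^{-1/2}|g|\big\|_2\le2\|g\|_2/P . \]

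\begin{lem}\label{lem:k}
There are functions $\kappa(t),\sigma_t(x)\ge0$, with $\int\kappa^2dt\le C$, $\|\sigma_t\|_2\le C$ and $\|\sigma_t\|_\infty\le P^{1/2}\kappa(t)$, such that the following bounds hold at each time.
\begin{itemize}
\item[(i)] $\|u\|_{H^j}\le CP^{j-1}$ for $j=1,2,3$, $\|u\|_\infty^2\le CP$, $\|u\|_\infty+P^{-1}\|\nabla u\|_\infty\le\kappa$, and
\[ \|u-\ph_t\|_2\le C\sqrt{m/N},\qquad\|(U_N*|u|^2)u-F\|_2\le C\kappa^2\sqrt{m/N}. \]
\item[(ii)] $\|k\|_2\le C$ and $\int V_N|s|^2\le CE$. For $h\in\{p,s\}$, the kernel $\nabla h$ has operator norm at most $CP$, and
\[ \|h_x\|_2\le C\min(\sigma(x),P^{3/2}),\qquad[(\nabla h)_x]\le C\sigma(x). \]
\item[(iii)] For $\upsilon\ge0$,
\[ \int\upsilon|\zeta|^2\le CP\kappa^2\|\upsilon\|_1,\qquad\int\upsilon|\nabla\zeta|^2\le CP^2\kappa^2\big(P\|\upsilon\|_1+\|\upsilon\|_{3/2}\big). \]
\end{itemize}
\end{lem}

The proof is in Appendix \ref{app:k}. With $\mathbb U_t=W(\sqrt Nu_t)T(k_t)$, the fluctuation dynamics is $\mathbb U_t^*e^{-i\cH_N(t-t')}\mathbb U_{t'}$. Its generator is
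\[ \mathcal L_N(t)=\mathbb U_t^*\cH_N\mathbb U_t+(i\partial_t\mathbb U_t^*)\mathbb U_t . \]
For an operator $A$ on $\cF$ we write $\wt A=\mathbb U_t^*A\mathbb U_t$. In particular
\[ \wt a_x=\sqrt Nu(x)+b_x,\qquad b_x=a_x+d_x,\qquad d_x=a(p_x)+a^*(s_x). \]
Since $[a_x,d_y]=s(x,y)$, we have $\wt a_x\wt a_y=a_xa_y+S_{xy}+Z(x,y)$, where
\begin{equation}\label{eq:S}
S_{xy}=\sqrt N\big(u(x)b_y+u(y)b_x\big)+d_xb_y+d_ya_x+\zeta(x,y).
\end{equation}

Next we define a Morawetz operator adapted to $V$. Let
\[ \nu=\la x\ra^{-4}+\la x\ra^6V^2,\qquad\nu_N=N^2\nu(N\cdot),\qquad j_E=E^{3/2}\la E^{1/2}x\ra^{-4},\qquad\mu_N=j_E*\nu_N . \]
Then $\|\nu_N\|_1+\|\mu_N\|_1\le C/N$, and
\begin{equation}\label{eq:nu}
V_N\le\nu_N,\qquad|r|V_N(r)\le\nu_N(r)^{1/2}\la Nr\ra^{-2}.
\end{equation}
For $\cF$-valued functions $v(x,y)$ we use the norm
\[ \|v\|_*^2=\int\nu_N\|v\|^2+\int\la Nr\ra^{-4}\|\nabla v\|^2 . \]
Let $X=\frac x{|x|}*\mu_N$ and $\varpi=\frac1{|x|}*\mu_N$. The field $X$ is odd, it is the gradient of a convex function, and
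\begin{equation}\label{eq:X}
\begin{gathered}
|X|\le C/N,\qquad\operatorname{div}X=2\varpi,\qquad|X(x)-X(y)|\le2|x-y|\varpi(x),\\
\varpi\le CM^{-1/2},\qquad|\nabla^j\varpi|\le CE^{j/2}\varpi\quad(j=1,2).
\end{gathered}
\end{equation}
On each sector $\cF_n$ we define
\[ \cM=-i\sum_{j<l}\Big(X(x_j-x_l)\cdot(\nabla_j-\nabla_l)+2\varpi(x_j-x_l)\Big),\qquad\cW_x=M^{-1/2}+\sum_l\varpi(x-x_l). \]
The operator $\cM$ is symmetric. Hardy's inequality gives $\varpi(x-\cdot)^2\le CN^{-2}(-\Delta)$, so that, uniformly in $x$,
\begin{equation}\label{eq:hardy}
\cW_x^2\le\frac2M+C\,\frac{\cN}M\,\frac{\cK}E\le C\rho\,\Theta^2 .
\end{equation}

In estimates involving a vector $\eta\in\cF_n$ we set $\bn=n+m$, and we write
\[ A\lesssim B\qquad\text{for}\qquad A\le C(1+n/M)^CB. \]
For instance, $\bn\lesssim M$. The next theorem is proved in Section \ref{sec:gen}.

\begin{thm}\label{thm:L}
In (i)--(iii), let $\eta\in\cF_n$ and $\eta'\in\cF_{n'}$.
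\begin{itemize}
\item[(i)] Up to a real constant, $\mathcal L_N(t)=\cH_N+\cC+\cC^*+\cE$. The operators $\cC$ and $\cE=\cE^*$ change the number of particles by at most four, and
\begin{align*}
|\la\eta',\cC\eta\ra|&\lesssim\kappa\,\bn^{1/2}\|aa\eta'\|_*\|\eta\|,&|\la\eta',[\cM,\cC]\eta\ra|&\lesssim\kappa\,\bn^{1/2}\|aa\eta'\|_*\|\Theta\eta\|,\\
|\la\eta',\cE\eta\ra|&\lesssim\kappa^2\bn\,\|\eta'\|\|\eta\|,&|\la\eta',[\cM,\cE]\eta\ra|&\lesssim\kappa^2\bn\,\|\Theta\eta'\|\|\Theta\eta\|.
\end{align*}
\item[(ii)] $\|S\eta\|_*^2+\int(\nu_N+\mu_N)\|\Theta S\eta\|^2\lesssim\kappa^2\bn\|\Theta\eta\|^2$, and $\int dz\,\|\Theta\wt a_z\eta\|^2\lesssim N\|\Theta\eta\|^2$.
\item[(iii)] $\|\cM\eta\|\lesssim\bn\|\Theta\eta\|$, and
\[ \la\eta,i[\cH_N,\cM]\eta\ra\ge8\pi\int\mu_N\|aa\eta\|^2-C\|aa\eta\|_*\Big(\int\nu_N\|\cW_xa_xa_y\eta\|^2\Big)^{1/2}. \]
\item[(iv)] There are constants $\delta,\beta_0>0$ with the following property. Let $G=G(\cN)>0$ satisfy $|\log G(n+1)-\log G(n)|\le3\delta$. Let $0\le\beta\le\beta_0$ and $w=G\,(1+\beta M\cW_x^2)^{1/2}$. Then, for all $\eta\in\cF$ and $x,y\in\R^3$,
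\begin{align}
\re\la G^2\eta,\wt\cH_N\eta\ra&\ge c\|\cK^{1/2}G\eta\|^2-E\|\rho G\eta\|^2,\label{eq:acc1}\\
\re\la w^2\eta,(\wt\cH_N+\wt I_x+\wt I_y)\eta\ra&\ge c\|\cK^{1/2}G\eta\|^2+c\|(I_x+I_y)^{1/2}w\eta\|^2-E\|\rho w\eta\|^2.\label{eq:acc2}
\end{align}
\end{itemize}
\end{thm}

\section{Growth of fluctuations}

Fix $\chi\in C_c^\infty(-\frac12,\frac12)$ with $0\le\chi\le1$ and $\chi=1$ on $[0,\frac14]$. On $\cF_N$, let
\[ \cN_+(t)=d\Gamma(1-|\ph_t\ra\la\ph_t|),\qquad\widehat\cN_t=\min(\cN_+(t)+m,M). \]

\begin{thm}\label{thm:N}
In either case (A) or (B), suppose that $M\ge C\log N$. Then, for all $\psi\in\cF_N$,
\begin{equation}\label{eq:growth}
\big\|\widehat\cN_t^{1/2}e^{-iH_Nt}\chi(H_N/E)\psi\big\|\le C\big\|\widehat\cN_0^{1/2}\psi\big\|
\end{equation}
for $|t|\le e^{cM}$, and for all $t\in\R$ if $V$ is monotone.
\end{thm}

We prove the dual bound, for negative powers, because this is the form to which Lemma \ref{lem:transfer} applies. Fix $\Phi\in\cF_N$ and a time $t_0$. Let $\chi_j=(H_N/E)^j\chi(H_N/E)$, and consider
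\[ \Psi_t=\big(e^{-iH_N(t-t_0)}\chi_j\Phi\big)_{j\ge0}\in\cF\otimes\ell^2,\qquad\xi_t=\mathbb U_t^*\Psi_t . \]
Operators on $\cF$ act componentwise, and Theorem \ref{thm:L} remains valid for such vectors. We have $\|\xi\|\le2\|\Phi\|$ and $i\partial_t\xi=\mathcal L_N(t)\xi$. The purpose of the extra index is to turn the energy cutoff into the equation
\begin{equation}\label{eq:eig}
\wt\cH_N\xi=E\,\Sigma\xi .
\end{equation}
Here $\Sigma$ is the left shift on $\ell^2$. It has norm one and commutes with all operators on $\cF$. The quantity to be controlled is
\[ \Lambda(t)=\la\xi_t,(\cN+m)^{-3/2}\xi_t\ra . \]

Let $\eps\in(0,1)$ be a small constant, chosen below, and assume $\delta\eps M\ge1$. Until $\eps$ is fixed, any dependence of constants on it is displayed. Define
\[ G(n)=\bn^{-5/4}\,\frac{\log(1+e^{\delta(\eps M-n)})}{\delta\eps M},\qquad\bar G(n)=\bn^{-5/4}\min\big(2,e^{\delta(\eps M-n)}\big),\qquad g(n)=\sum_{l\ge n}G(l)^2 . \]
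The weight $G\le\bar G$ satisfies the hypothesis of Theorem \ref{thm:L}(iv), and $G(n)\ge\frac12\bn^{-5/4}$ for $n\le\eps M/2$. For $|n-n'|\le4$ we have
\begin{equation}\label{eq:G}
\begin{gathered}
|G(n')^2-G(n)^2|\lesssim\frac{G(n')\bar G(n)}{\eps\,\bn},\qquad|g(n')-g(n)|\le CG(n')G(n),\\
c\,\bn^{-3/2}-C_\eps(\bn+M)^{-3/2}\le g(n)\le C\bn^{-3/2}.
\end{gathered}
\end{equation}
Apply \eqref{eq:acc1} with the weight $G_1=(\cN+m)^{-3/4}\rho^{-1}$ and use \eqref{eq:eig}. This gives $\|\Theta G_1\xi\|^2\le C\Lambda$. If $\xi^{(n)}$ denotes the $n$-particle component of $\xi$, it follows that for each fixed $j$
\begin{equation}\label{eq:sum}
\sum_n(1+n/M)^j\,\bn\,\bar G(n)^2\|\Theta\xi^{(n)}\|^2\le C_j\Lambda .
\end{equation}
We use \eqref{eq:sum} whenever we sum the bounds of Theorem \ref{thm:L} over sectors.

The positive term in the Morawetz inequality is
\[ \cD(t)=\int\mu_N\|a_xa_yG\xi_t\|^2 . \]
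It measures the density of pairs on the scale $E^{-1/2}$. The next proposition shows that it also controls the smaller scale $1/N$ of the potential.

\begin{prop}\label{prop:loc}
There is a function $\cT(t)\ge0$ such that, with $\cR=\kappa^2\Lambda+\cT$,
\begin{equation}\label{eq:loc}
\|aaG\xi\|_*^2\le C(\cD+\cR),\qquad\int\nu_N\|\cW_xa_xa_yG\xi\|^2\le C(\eps\cD+\cR).
\end{equation}
It satisfies $\cT(t)\le CN^3e^{-\delta\eps M}\|\Phi\|^2$. If $V$ is monotone, $\int_\R\cT\,dt$ obeys the same bound.
\end{prop}

\begin{proof}
Let $v(x,y)=(\wt a_x\wt a_y-Z(x,y))\xi=(a_xa_y+S_{xy})\xi$ and $H^{(2)}=-\Delta_x-\Delta_y+V_N(x-y)$. From $a_xa_y\cH_N=(H^{(2)}+I_x+I_y+\cH_N)a_xa_y$ and \eqref{eq:eig} we obtain
\begin{equation}\label{eq:v}
\big(H^{(2)}+\wt\cH_N+\wt I_x+\wt I_y-E\Sigma\big)v=-(H^{(2)}Z)\xi-Z(\wt I_x+\wt I_y)\xi .
\end{equation}
Let $Y(r)=e^{-\sqrt E|r|}/(4\pi|r|)$ and $J=EY+\sqrt E|\nabla Y|$, so that $\|Y\|_1=1/E$ and $\|J\|_1\le C$. Let $w$ be as in Theorem \ref{thm:L}(iv). We claim that, for even $\upsilon\ge0$ with $\|\upsilon\|_1\le C/N$,
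\begin{equation}\label{eq:star}
\int\upsilon\|wv\|^2+\int(Y*\upsilon)\big(\|G\nabla v\|^2+\|\cK^{1/2}Gv\|^2\big)\le C\int(J*\upsilon)\|\rho wv\|^2+C(1+\beta M)\kappa^2\Lambda .
\end{equation}

{\it Step 1: proof of \eqref{eq:star}.} Pair \eqref{eq:v} with $(Y*\upsilon)w^2v$, integrate over $x,y$ and take the real part. We have $-\Delta(Y*\upsilon)=\upsilon-EY*\upsilon$ and, by \eqref{eq:X}, $|\nabla_x^jw^2|\le CE^{j/2}w^2$ for $j=1,2$. Since $V_N\ge0$, integration by parts shows that $H^{(2)}-E\Sigma$ contributes at least
\[ \int(Y*\upsilon)\|w\nabla v\|^2+\int\upsilon\|wv\|^2-C\int(J*\upsilon)\|wv\|^2 . \]
For $\wt\cH_N+\wt I_x+\wt I_y$ we use \eqref{eq:acc2}. It remains to estimate the two source terms.

By the scattering equation,
\[ H^{(2)}Z=-Nf_N(\Delta_x+\Delta_y)(u\otimes u)-2N\nabla f_N\cdot(\nabla_x-\nabla_y)(u\otimes u). \]
The function $(\nabla_x-\nabla_y)(u\otimes u)$ vanishes at $r=0$. By Lemma \ref{lem:k}(i), the $L^2$ norm of $H^{(2)}Z$ at fixed $r$ is therefore at most $CNP\kappa(1+|r||\nabla f_N(r)|)$. By \eqref{eq:f},
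\[ |x||\nabla f|\le|x|^{-1}*V+|x|^{-2}*(|x|V)\in L^6 . \]
Thus $\||r|\nabla f_N\|_6^2\le C/N$, while $\|Y\|_{3/2}\le CE^{-1/2}$. It follows that
\[ E^{-1}\int(Y*\upsilon)|H^{(2)}Z|^2\le CE^{-2}NP^2\kappa^2\le C\kappa^2 . \]
Also $\sup_x\|w\xi\|^2\le C(1+\beta M)\Lambda$, by \eqref{eq:hardy} and \eqref{eq:sum}. By the Cauchy-Schwarz inequality, the first source term is bounded by the right side of \eqref{eq:star}.

For the second one, write
\[ |\la w^2v,Z\wt I_x\xi\ra|\le\int dz\,V_N(x-z)\,\|w^{-1}\wt a_zw^2v\|\;|Z|\,\|w\wt a_z\xi\| . \]
The weight $w$ is a multiplication operator. By \eqref{eq:X}, it changes by at most a constant factor when a particle is added or removed. Hence, pointwise in the particle positions,
\[ |w^{-1}\wt a_zw\eta|\le C\big(a_z+\sqrt N|u(z)|+a(|p_z|)+a^*(|s_z|)\big)|\eta| . \]
Lemma \ref{lem:k} then gives
\[ \int dz\,V_N(x-z)\|w^{-1}\wt a_zw^2v\|^2\le C\|I_x^{1/2}wv\|^2+CE\|\rho wv\|^2 . \]
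With a small factor from the Cauchy-Schwarz inequality, the term with $I_x$ is absorbed by \eqref{eq:acc2}. For the other factor, we use $\int dy\,(Y*\upsilon)|Z|^2\le C\kappa^2|u(x)|^2/P$ and $V_N*|u|^2\le CP/N$ to get
\[ \int(Y*\upsilon)|Z|^2\int dz\,V_N(x-z)\|w\wt a_z\xi\|^2\le\frac{C\kappa^2}N\int dz\,\sup_x\|w\wt a_z\xi\|^2\le C(1+\beta M)\kappa^2\Lambda . \]
The last step follows from \eqref{eq:hardy}, Theorem \ref{thm:L}(ii) and \eqref{eq:sum}. The term with $\wt I_y$ is treated in the same way. This proves \eqref{eq:star}.

{\it Step 2: iteration.} Define
\[ \cT=e^{-\delta\eps M}\int\upsilon_*\|v\|^2,\qquad\upsilon_*=\mu_N+\sum_{j=1}^4J^{*j}*\nu_N . \]
On $\cN\le2\eps M$ we have $\rho\le3$. On $\cN>2\eps M$ we have $\rho^2w^2\le C(1+\cN)^4e^{-\delta\cN}\le Ce^{-\delta\eps M}$. Moreover
\[ J^{*4}\le Cj_E,\qquad J*\mu_N\le C\mu_N,\qquad Y*\mu_N\ge c\mu_N/E,\qquad Y*\nu_N\ge c\la Nr\ra^{-4}. \]
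For the first of these, scale to $E=1$ and apply Young's inequality to $e^{|r|/2}J\in L^{4/3}$. The others follow directly from the definitions and $E\le N^2$. Applying \eqref{eq:star} with $\upsilon=J^{*j}*\nu_N$ for $j=0,1,2,3$, we find
\begin{equation}\label{eq:star2}
\int\nu_N\|wv\|^2+\int\la Nr\ra^{-4}\|G\nabla v\|^2\le C\int\mu_N\|wv\|^2+C(1+\beta M)\cR .
\end{equation}
Let $\cD'=\int\mu_N\|Gv\|^2$. For $\beta=0$, \eqref{eq:star2} reads $\|Gv\|_*^2\le C(\cD'+\cR)$. For $\beta=0$ and $\upsilon=\mu_N$, \eqref{eq:star} gives
\[ \int\mu_N\|\cK^{1/2}Gv\|^2\le CE(\cD'+\cR). \]
For $\beta=\beta_0$ we have $w^2\simeq M\cW_x^2G^2$. We use \eqref{eq:star2}, and then \eqref{eq:hardy} on $\cN\le2\eps M$. Since $1/M\le\eps$,
\[ \int\nu_N\|\cW_xGv\|^2\le C\int\mu_N\|\cW_xGv\|^2+C\cR\le C(\eps\cD'+\cR). \]
By Theorem \ref{thm:L}(ii), \eqref{eq:hardy} and \eqref{eq:sum}, each of $\|Gv\|_*^2$, $\cD'$ and $\int\nu_N\|\cW_xGv\|^2$ is at most $C\kappa^2\Lambda$ when $v$ is replaced by $S\xi$. As $aa\xi=v-S\xi$ and $G(n+2)\simeq G(n)$, this proves \eqref{eq:loc}.

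{\it Step 3: the remainder $\cT$.} We have $J+j_E\le C\sqrt E|r|^{-2}$, and $\Psi_t$ has $N$ particles and energy at most $E$. By Hardy's inequality,
\[ \int\upsilon_*\|v\|^2\le C\int dxdy\,\|\nabla_xv\|^2\le C\big(NE+\|\nabla Z\|_2^2\big)\|\xi\|^2\le CN^3\|\Phi\|^2 . \]
Now let $V$ be monotone. Define $\cM_*$ like $\cM$, with $\upsilon_*$ in place of $\mu_N$. By \eqref{eq:KM} and \eqref{eq:VM} below and the observation following them,
\[ \partial_t\la\Psi_t,\cM_*\Psi_t\ra\ge8\pi\int\upsilon_*\|aa\Psi_t\|^2 . \]
By Hardy's inequality, $|\la\Psi_t,\cM_*\Psi_t\ra|\le C\sqrt{NE}\|\Phi\|^2$. Since $\int\upsilon_*|Z|^2\le CN\kappa^2$, the bound on $\int_\R\cT\,dt$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:N}]
We differentiate $\la\xi,G^2\cM\xi\ra$. Note that $G$ commutes with $\cM$ and $\cH_N$. For $A=\cC$ or $A=\cE$,
\[ \la\xi^{(n')},[G^2\cM,A]\xi^{(n)}\ra=G(n')^2\la\xi^{(n')},[\cM,A]\xi^{(n)}\ra+\big(G(n')^2-G(n)^2\big)\la\xi^{(n')},A\cM\xi^{(n)}\ra . \]
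By Theorem \ref{thm:L}(i),(iii), \eqref{eq:G} and \eqref{eq:sum}, the sum over $n,n'$ is bounded by
\[ C_\eps\big(\kappa\Lambda^{1/2}\|aaG\xi\|_*+\kappa^2\Lambda\big). \]
The term with $\cC^*$ is handled by taking adjoints. Together with Theorem \ref{thm:L}(iii) and Proposition \ref{prop:loc}, this gives
\[ \partial_t\la\xi,G^2\cM\xi\ra\ge8\pi\cD-C(\cD+\cR)^{1/2}(\eps\cD+\cR)^{1/2}-C_\eps(\cD+\cR)^{1/2}\cR^{1/2}\ge\cD-C_\eps\cR, \]
provided $\eps$ is small enough. We fix such an $\eps$. Since $|\la\xi,G^2\cM\xi\ra|\le C\Lambda$, we obtain on every compact interval $I$ the Morawetz estimate
\begin{equation}\label{eq:mor}
\int_I\cD\,dt\le C\sup_I\Lambda+C\int_I\cR\,dt .
\end{equation}
The operator $g(\cN)$ commutes with $\cH_N$, so the same bounds yield
\[ |\partial_t\la\xi,g(\cN)\xi\ra|\le C(\cD+\cR)^{1/2}\cR^{1/2}. \]
Suppose that $\int_I\kappa^2dt\le\theta^2\le1$. By \eqref{eq:mor} and \eqref{eq:G}, for any $t'\in I$,
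\[ \sup_I\Lambda\le C\Lambda(t')+C\sup_I\la\xi,(\cN+m+M)^{-3/2}\xi\ra+C\theta\sup_I\Lambda+\frac C\theta\int_I\cT\,dt . \]
We choose the constant $\theta$ so small that the third term can be absorbed. By Lemma \ref{lem:transfer}, the second term is at most $CN^{-1/2}M^{-1}\|\Phi\|^2$. Because $M\ge C\log N$, the same is true of the last term if $I\subset[-e^{cM},e^{cM}]$ or if $V$ is monotone. Since $\int\kappa^2dt\le C$, a bounded number of such intervals connects $t_0$ to $0$. Hence
\[ \Lambda(0)\le C\Lambda(t_0)+CN^{-1/2}M^{-1}\|\Phi\|^2 \]
for all $t_0$ in the stated range. By Lemma \ref{lem:transfer} again,
\begin{equation}\label{eq:dual}
\|(\cN_+(0)+m)^{-1/2}e^{iH_Nt_0}\chi_0\Phi\|^2\le C\sum_j\|(\cN_+(t_0)+m)^{-1/2}\chi_j\Phi\|^2+\frac CM\|\Phi\|^2 .
\end{equation}

Next we remove $\chi_j$ from the right side. Let $\cN_+=\cN_+(t_0)$, and let $\pi_i$ project the $i$-th particle onto $\ph_{t_0}$. Then $\|\nabla_i\pi_i\|\le C$. Since $\|V_N*|\ph_{t_0}|^2\|_{3/2}\le C/N$, also
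\[ \|V_N(x_i-x_l)^{1/2}\pi_i\psi\|^2\le CN^{-1}\|\nabla_l\psi\|^2 . \]
By the Cauchy-Schwarz inequality, these bounds imply
\[ |\la\psi',[H_N,\cN_+]\psi\ra|\le C\|(H_N+N)^{1/2}\psi'\|\,\|(H_N+N)^{1/2}\psi\| . \]
Therefore $Q=(1+H_N/E)^{-1}$ satisfies $\|[\cN_+,Q]\|\le C$. We can write $\chi_j=F_j(Q)$, with $F_j\in C_c^\infty(\frac23,2)$ and $\|F_j\|_{H^2}\le c_j:=C(1+j)^22^{-j}$. Fourier inversion gives $\|[\cN_+,\chi_j]\|\le Cc_j$, and so $\|(\cN_++m)^{-1}\chi_j(\cN_++m)\|\le Cc_j$. By interpolation, the same bound holds with the powers $\mp\frac12$. Thus \eqref{eq:dual} implies
\[ \big\|\widehat\cN_0^{-1/2}e^{iH_Nt_0}\chi_0\,\widehat\cN_{t_0}^{1/2}\big\|\le C, \]
and \eqref{eq:growth} follows by taking the adjoint.

Finally, for fixed $N$ and $t$, both sides of \eqref{eq:growth} are continuous in $\la x\ra^3V\in L^2$ and in $\ph\in H^1$. This follows from resolvent convergence of $H_N$, continuity of $a_0$ and \eqref{eq:lip}. Monotone potentials can be approximated by monotone ones in $C_c^\infty$. The smoothness assumptions can therefore be removed.
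\end{proof}

\section{Proof of the main theorem}

By \eqref{eq:growth} and $\widehat\cN_t\le M$, every normalized $\psi_N$ satisfies, for $t$ in the range of Theorem \ref{thm:N},
\begin{equation}\label{eq:key}
\frac1M\la\psi_{N,t},\widehat\cN_t\psi_{N,t}\ra\le CP\Big(\alpha_N+\frac mN\Big)+2\|\mathbf 1(H_N>PN/4)\psi_N\|^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:depl}]
Use \eqref{eq:key} in case (B) with $P=4D$, and note that $\cN_+(t)/N\le\widehat\cN_t/M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $e(t)=N^{-1/2}\la\psi_{N,t},(\cN_+(t)+1)^{1/2}\psi_{N,t}\ra$. We first show that the left side of \eqref{eq:main} is at most $C_ke(t)$. Let $A$ act on the first $k$ particles, with $\|A\|\le1$. Put $\Pi=|\ph_t\ra\la\ph_t|^{\otimes k}$ and $A'=A-\tr A\Pi$. Then $\Pi A'\Pi=0$, and $A'$ changes $\cN_+(t)$ by at most $k$. The components $\psi^{[n]}=\mathbf 1(\cN_+(t)=n)\psi_{N,t}$ are symmetric, so $\|(1-\Pi)\psi^{[n]}\|^2\le\frac{kn}N\|\psi^{[n]}\|^2$. Therefore
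\[ |\la\psi_{N,t},A'\psi_{N,t}\ra|\le C_k\sum_{|n-n'|\le k}\Big(\frac{n+n'}N\Big)^{1/2}\|\psi^{[n]}\|\|\psi^{[n']}\|\le C_ke(t). \]

Now let $1\le P\le cN/\log N$, and let $D\ge1$ be any number with $\la\psi_N,H_N\psi_N\ra\le DN$. For $n\le N$ we have $((n+1)/N)^{1/2}\le P^{-1}+2\min(n+m,M)/M$. By \eqref{eq:key} in case (A) and Markov's inequality,
\begin{equation}\label{eq:e}
e(t)\le C\big(P(\alpha_N+1/N)+D/P\big)
\end{equation}
for $|t|\le t_*:=e^{cM}$, and for all $t$ if $V$ is monotone.

To treat later times, let $R'=t_*^{1/8}$ and suppose first that $\|x\ph\|_2\le CR'$. With $q_i=1-|\ph_t\ra\la\ph_t|_i$, the operator $q_iq_jV_N(x_i-x_j)q_iq_j$ commutes with $\cN_+(t)$. It differs from $V_N(x_i-x_j)$ by an operator of norm at most $C\|V_N\|_2\|\ph_t\|_\infty$. Since $\dot e$ is the expectation of
\[ i\Big[\sum_{i<j}V_N(x_i-x_j)-8\pi a_0\sum_j|\ph_t(x_j)|^2,\;N^{-1/2}(\cN_+(t)+1)^{1/2}\Big], \]
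we get $|\dot e(t)|\le CN^{5/2}(\|\ph_t\|_\infty+\|\ph_t\|_\infty^2)$. Apply the Sobolev and Gagliardo-Nirenberg inequalities to $e^{-i|x|^2/4t}\ph_t$. With Proposition \ref{prop:GP}, this gives
\[ \|\ph_t\|_\infty\le C|t|^{-1}\sqrt{R'}\,\|(x+2it\nabla)\ph_t\|_6^{1/2}. \]
H\"older's inequality in time and Proposition \ref{prop:GP} now yield
\[ \int_{|t|>t_*}|\dot e|\,dt\le CN^{5/2}\big(R't_*^{-1/4}+R'^2t_*^{-3/2}\big)\le C/N, \]
because $M\ge C\log N$. Thus \eqref{eq:e} holds for all $t$ in this case.

For a general $\ph$ with $\tau(R')\le\frac12$, cut $\ph$ off smoothly between $|x|=R'$ and $|x|=2R'$, and normalize. The resulting $\ph'$ satisfies $\|\ph'\|_{H^1}\le C$, $\|x\ph'\|_2\le2R'$ and $\|\ph-\ph'\|_2^2\le C\tau(R')$. The depletion of $\psi_N$ relative to $\ph'$ is at most $2\alpha_N+C\tau(R')$. We apply \eqref{eq:e} to $\ph'$ and use \eqref{eq:lip}, together with $\sqrt\tau\le P\tau+1/P$. For all $t\in\R$ we obtain
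\begin{equation}\label{eq:lin}
\tr\Big|\gamma^{(k)}_{N,t}-|\ph_t\ra\la\ph_t|^{\otimes k}\Big|\le C_k\Big(P\Big(\alpha_N+\frac1N+\tau(R')\Big)+\frac DP\Big).
\end{equation}
This is trivially true if $\tau(R')>\frac12$. By \eqref{eq:e}, the term $\tau(R')$ can be omitted if $|t|\le t_*$ or if $V$ is monotone.

Choose $P=\sqrt D\,(\alpha_N+1/N+\tau(R))^{-1/2}$, omitting $\tau(R)$ in the two special cases. Then $M\ge\sqrt{N/D}\ge(\log N)^{3/2}$. So $P\le cN/\log N$ for large $N$, and $R\le R'$ if the constant in the definition of $R$ is small enough. Now \eqref{eq:lin} gives \eqref{eq:main}. If $P<1$ or $N$ is bounded, \eqref{eq:main} is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fock}]
We may assume that $N$ is large, and we let constants depend on $D$. Let $\Psi=W(\sqrt N\ph)\psi$. Shifting the fields and using $NV_N*|\ph|^2\le C(-\Delta)$, we find
\[ \la\Psi,\cH_N\Psi\ra\le CN,\qquad\la\Psi,d\Gamma(1-|\ph\ra\la\ph|)\Psi\ra\le D . \]
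Since $a(\ph)+a^*(\ph)\le2\sqrt{\cN+1}$, also
\[ \la\Psi,(\sqrt{\cN+1}-\sqrt N)^2\Psi\ra\le\la\psi,(\cN+1)\psi\ra\le D+1 . \]
The density $\Gamma^{(1)}_{N,t}$ is the convex combination of the densities of the sectors, with weights $\varrho_n=n\|\Psi^{(n)}\|^2/\la\Psi,\cN\Psi\ra$. Let $\alpha_n$ be the initial depletion, and $D_n-1$ the energy per particle, of the normalized $n$-th sector. The three bounds above give
\[ \sum_n\varrho_nD_n\le C,\qquad\sum_n\varrho_n\alpha_n\le\frac CN,\qquad\sum_n\varrho_n\min\big(1,|n/N-1|\big)\le\frac C{\sqrt N}. \]
For $N/2\le n\le2N$, the restriction of $\cH_N$ to $\cF_n$ is the Hamiltonian $H_n$ with the potential $(N/n)^2V(N\cdot/n)$. These potentials satisfy our assumptions uniformly and have scattering length $a_0n/N$. Apply \eqref{eq:lin} with $P=\sqrt n$, and then \eqref{eq:lip}. The error in the $n$-th sector is at most
\[ C\big(\sqrt N\alpha_n+D_n/\sqrt N+\min(1,|n/N-1|)\big), \]
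and this is trivially true for all other $n$. Here the term $\tau(R')$ is either absent or, if $\log(2+|x|)\ph\in L^2$, at most $C/N$. Summing over $n$ proves the claim.
\end{proof}

\section{Key bounds on the generator}\label{sec:gen}

In this section we prove Theorem \ref{thm:L}.

\subsection{Computation of $\mathcal L_N(t)$}

All identities in this subsection hold up to additive constants. With $W=W(\sqrt Nu_t)$,
\[ W^*\cK W+(i\partial_tW^*)W=\cK-\sqrt N\big(a^*(F)+a(F)\big). \]
Let $B=B(k_t)$, $T=e^B$ and $\mathcal P=\frac12\int V_NZ\,a_x^*a_y^*+\text{h.c.}$ Equation \eqref{eq:k} says that $[\cK,B]-i\dot B=-\mathcal P$. Hence
\[ T^*\cK T+(i\partial_tT^*)T=\cK-\int_0^1e^{-\theta B}\mathcal Pe^{\theta B}d\theta . \]
For the potential energy we insert $\wt a_x\wt a_y=(a_xa_y+S_{xy})+Z$ and get
\[ \wt\cV=\frac12\int V_N(a_xa_y+S_{xy})^*(a_xa_y+S_{xy})+\Big(\frac12\int V_NZ\,\wt a_x^*\wt a_y^*+\text{h.c.}\Big). \]
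The last bracket equals $T^*\mathcal PT+\sqrt N\big(b^*((U_N*|u|^2)u)+\text{h.c.}\big)$. We conclude that $\mathcal L_N=\cH_N+\cC+\cC^*+\cE$, with
\[ \cC=\frac12\int V_N\,a_x^*a_y^*S_{xy},\qquad\cE=\frac12\int V_N\,S_{xy}^*S_{xy}+\mathcal Q, \]
\[ \mathcal Q=\int_0^1\big(e^{-B}\mathcal Pe^B-e^{-\theta B}\mathcal Pe^{\theta B}\big)d\theta+\sqrt N\Big(b^*\big((U_N*|u|^2)u-F\big)+\text{h.c.}\Big). \]
Expand the first term of $\mathcal Q$ with \eqref{eq:bog}. The operator $\mathcal P$ itself cancels. Every other term contains the kernel $V_NZ$, of operator norm at most $C\kappa^2$, composed with at least one kernel of bounded Hilbert-Schmidt norm. So $\mathcal Q$ is a normally ordered polynomial of degree two. Its quadratic kernels have $L^2$ norm at most $C\kappa^2$. By Lemma \ref{lem:k}(i), its linear kernels have $L^2$ norm at most $C\kappa^2\sqrt m$.

\subsection{Analysis of $S_{xy}$}

Let $\eta\in\cF_n$ and $\lambda=(\bn/E)^{1/2}$. Then $\bn/N\lesssim\lambda$, $N^{-1}\le\lambda$ and $\lambda P\lesssim1$. For an operator-valued function $A$ of $x$, or of $(x,y)$, put
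\[ \|A\eta\|_\flat=\|\Theta A\eta\|+\lambda\|(\nabla A)\eta\|+\|[\cM,A]\eta\| . \]
We claim that
\begin{equation}\label{eq:fields}
\int dx\,\|a_x\eta\|_\flat^2\lesssim\bn\|\Theta\eta\|^2,\qquad\|d_x\eta\|_\flat\lesssim\sigma(x)\bn^{1/2}\|\Theta\eta\|,\qquad\|d_x\eta\|\le C\sigma(x)\bn^{1/2}\|\eta\| .
\end{equation}
The last bound follows from \eqref{eq:a} and Lemma \ref{lem:k}(ii). Next, $[a_x,\cM]=\cM_xa_x$, where
\[ \cM_x=-i\sum_l\Big(X(x-x_l)\cdot(\nabla_x-\nabla_l)+2\varpi(x-x_l)\Big). \]
By \eqref{eq:X} and \eqref{eq:hardy}, $\|\cM_xv(x)\|\lesssim\lambda\|\nabla_xv(x)\|+\|\Theta v(x)\|$ for functions $v$ with values in $\cF_{n-1}$ or $\cF_n$. This proves the first bound in \eqref{eq:fields}, and also
\begin{equation}\label{eq:Ma}
\|[\cM,a(h)]\eta\|\lesssim\bn^{1/2}\|h\|_2\|\Theta\eta\| .
\end{equation}
Use \eqref{eq:a} with $A=P^2-\Delta$, together with $\|\Theta|\eta|\|\le\|\Theta\eta\|$. This gives
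\begin{equation}\label{eq:abs}
\lambda\big\|a^\sharp(|h|)|\eta|\big\|\lesssim\bn^{1/2}[h]\,\|\Theta\eta\|,
\end{equation}
which controls $\lambda\nabla_xd_x$ by Lemma \ref{lem:k}(ii). In the commutator $[\cM,a^*(h)]\eta=\int dx\,a_x^*\cM_x(h(x)\eta)$, the term containing $\nabla h$ is pointwise bounded by $C\frac nNa^*(|\nabla h|)|\eta|$. Moreover,
\[ \|\cK^{1/2}a^\sharp(h)\eta\|\le\sqrt{n+1}\,\|h\|_2\|\cK^{1/2}\eta\|+\|\nabla h\|_2\|\eta\| . \]
With \eqref{eq:Ma} and \eqref{eq:abs}, we obtain
\[ \|[\cM,a^\sharp(h)]\eta\|+\|\Theta a^\sharp(h)\eta\|\lesssim\bn^{1/2}\big(\|h\|_2+[\nabla h]\big)\|\Theta\eta\| . \]
Taking $h=p_x$ and $h=s_x$ completes the proof of \eqref{eq:fields}.

Apart from $\zeta$, every term of \eqref{eq:S} has the form $A_xA'_y$ or $A_yA'_x$, with $A\in\{\sqrt Nu,d\}$ and $A'\in\{a,b\}$. Since $\sigma\bn^{1/2}\lesssim\kappa\sqrt N$, Lemma \ref{lem:k}(i) and \eqref{eq:fields} give
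\begin{align*}
\sup_x\|A_x\eta\|&\lesssim\kappa\sqrt N\|\eta\|,&\sup_x\|A_x\eta\|_\flat&\lesssim\kappa\sqrt N\|\Theta\eta\|,\\
\int dy\,\|A'_y\eta\|^2&\lesssim\bn\|\eta\|^2,&\int dy\,\|A'_y\eta\|_\flat^2&\lesssim\bn\|\Theta\eta\|^2 .
\end{align*}
We combine these using the Leibniz rule for $\nabla$ and for $[\cM,\cdot]$, and we use Lemma \ref{lem:k}(iii) for $\zeta$. For $\upsilon\ge0$ with $\|\upsilon\|_1\le C/N$, the result is
\begin{equation}\label{eq:S1}
\int\upsilon\|S\eta\|^2\lesssim\kappa^2\bn\|\eta\|^2,\qquad\int\upsilon\big(\|\Theta S\eta\|^2+\|[\cM,S]\eta\|^2\big)\lesssim\kappa^2\bn\|\Theta\eta\|^2 .
\end{equation}
If in addition $\|\upsilon\|_{3/2}\le C$, then
\begin{equation}\label{eq:S2}
\lambda^2\int\upsilon\|\nabla S\eta\|^2\lesssim\kappa^2\bn\|\Theta\eta\|^2 .
\end{equation}
Part (ii) of the theorem follows from \eqref{eq:fields}, \eqref{eq:S1}, and \eqref{eq:S2} with $\upsilon=N^2\la Nr\ra^{-4}$.

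\subsection{Commutators with $\cM$}

The first bound in (iii) follows from $\cM=\frac12\int dx\,a_x^*\cM_xa_x$ and \eqref{eq:fields}. Write $X=\nabla\mathsf a$ and $\mathcal A=\sum_{j<l}\mathsf a(x_j-x_l)$. Then $\mathcal A$ is convex on $\R^{3n}$ and $\cM=\frac i2[\cK,\mathcal A]$. Since $\Delta^2\mathsf a=-8\pi\mu_N$,
\begin{equation}\label{eq:KM}
\la\eta,i[\cK,\cM]\eta\ra=2\la\nabla\eta,(\nabla^2\mathcal A)\nabla\eta\ra-\tfrac12\la\eta,(\Delta^2\mathcal A)\eta\ra\ge8\pi\int\mu_N\|aa\eta\|^2 .
\end{equation}
With $\cY_{xy}=2X(x-y)+\sum_l\big(X(x-x_l)-X(y-x_l)\big)$, we also have
\begin{equation}\label{eq:VM}
\la\eta,i[\cV,\cM]\eta\ra=-\frac12\int\nabla V_N\cdot\la a_xa_y\eta,\cY_{xy}\,a_xa_y\eta\ra .
\end{equation}
By convexity, $(x-y)\cdot\cY_{xy}\ge0$. Hence \eqref{eq:VM} is non-negative if $V$ is monotone. These facts use only that $\mu_N$ is even, non-negative and integrable.

For general $V$, \eqref{eq:X} gives $|\cY_{xy}|\le C|r|\cW_x$ and $|\operatorname{div}_x\cY_{xy}|\le C\cW_x$. After integration by parts in $x$, the modulus of \eqref{eq:VM} is at most
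\[ C\int V_N\big(\|aa\eta\|+|r|\,\|\nabla aa\eta\|\big)\|\cW_xa_xa_y\eta\| . \]
With \eqref{eq:nu} and the Cauchy-Schwarz inequality, this proves (iii).

We turn to (i). The bounds on $\cC$, on $\int V_NS^*S$, and on the commutator of the latter with $\cM$ follow directly from \eqref{eq:S1}. The bound on $\mathcal Q$ follows from \eqref{eq:a}. Up to adjoints, the terms of $\mathcal Q$ have the form $a(h)$ or $\int dx\,a_x^*a^\sharp(h_x)$. By \eqref{eq:Ma} and its adjoint,
\[ |\la\eta',[\cM,a^\sharp(h)]\eta\ra|\lesssim\bn^{1/2}\|h\|_2\|\Theta\eta'\|\|\Theta\eta\| . \]
The Leibniz rule and the first bound in \eqref{eq:fields} then give the required estimate for $[\cM,\mathcal Q]$.

It remains to treat $[\cM,\cC]$. Let $v=aa\eta'$ and $v'=S\eta$, and write $[a_xa_y,\cM]=\cM_{xy}a_xa_y$. Then
\[ 2\la\eta',[\cM,\cC]\eta\ra=\int V_N\la v,[\cM,S]\eta\ra+\int V_N\la\cM_{xy}v,v'\ra . \]
The first term is controlled by \eqref{eq:S1}. Up to a multiplication operator bounded by $C(\cW_x+\cW_y)$, the operator $i\cM_{xy}$ equals
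\[ \cY_{xy}\cdot\nabla_x+\Big(\sum_lX(y-x_l)-X(x-y)\Big)\cdot(\nabla_x+\nabla_y)-\sum_l\big(X(x-x_l)+X(y-x_l)\big)\cdot\nabla_l . \]
The derivatives $\nabla_x+\nabla_y$ and $\nabla_l$ annihilate $V_N(x-y)$, so we can move them from $v$ to $v'$. This produces further terms bounded by $C(\cW_x+\cW_y)$. In the first term we leave the derivative on $v$ and use $|\cY_{xy}|\le C|r|\cW_x$. By \eqref{eq:hardy},
\[ \Big|\int V_N\la\cM_{xy}v,v'\ra\Big|\lesssim\int V_N\Big(|r|\,\|\nabla v\|\|\Theta v'\|+\|v\|\big(\|\Theta v'\|+\lambda\|\nabla v'\|\big)\Big)\lesssim\kappa\,\bn^{1/2}\|v\|_*\|\Theta\eta\| . \]
The last step uses \eqref{eq:nu}, \eqref{eq:S1} with $\upsilon=\nu_N$, and \eqref{eq:S2} with $\upsilon=V_N$. This proves (i).

\subsection{Weighted lower bounds for $\wt\cH_N$}

We prove \eqref{eq:acc2}. The proof of \eqref{eq:acc1} is the same, with $\beta=0$ and without $I_x,I_y$. Let
\[ A=\wt\cH_N+\wt I_x+\wt I_y+E\rho^2,\qquad A_0=\cH_N+I_x+I_y+E\rho^2 . \]
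We first show that $A\simeq A_0$, with constants independent of $\delta$. Put $\phi_z=\wt a_z-a_z=\sqrt Nu(z)+d_z$. By Lemma \ref{lem:k}, which in particular gives $\|\nabla s\|_2^2\le CE$, we have for all $\eta\in\cF$
\begin{gather*}
\sup_z\|\phi_z\eta\|^2\le CNP^2\|\rho^{1/2}\eta\|^2,\qquad\int dz\,\|\phi_z\eta\|^2\le CN\|\rho^{1/2}\eta\|^2,\\
\int dz\,\|\nabla_z\phi_z\eta\|^2\le C\la\eta,(E+P^2\cN)\eta\ra\le CE\|\rho\eta\|^2 .
\end{gather*}
Furthermore,
\[ \wt a_z\wt a_{z'}-a_za_{z'}=\sqrt Nu(z')\phi_z+\phi_zb_{z'}+\phi_{z'}a_z+s(z,z'). \]
Using $\|V_N\|_1\le C/N$, $\|u\|_\infty^2\le CP$ and $\int V_N|s|^2\le CE$, we get
\[ \int V_N\|(\wt a\wt a-aa)\eta\|^2+\sup_x\int dz\,V_N(x-z)\|\phi_z\eta\|^2\le CE\|\rho\eta\|^2 . \]
The forms $A$ and $A_0$ are sums of squares, so the triangle inequality gives $A\simeq A_0$.

Decompose $A=\sum_{|j|\le4}A^{(j)}$, where $A^{(j)}$ changes the number of particles by $j$. Each $A^{(j)}$ is a Fourier coefficient of $e^{i\theta\cN}Ae^{-i\theta\cN}$, and $A_0$ commutes with $\cN$. Hence $\|A_0^{-1/2}A^{(j)}A_0^{-1/2}\|\le C$. It follows that $A_G=GAG^{-1}$ satisfies
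\[ \|A_0^{-1/2}(A_G-A)A_0^{-1/2}\|\le C\delta . \]
We fix $\delta$ so small that $\re A_G\ge cA_0$.

For $\eta,\eta'$ with finitely many particles, consider the function
\[ \theta\mapsto\la\eta',e^{-i\theta\cW_x}A_Ge^{i\theta\cW_x}\eta\ra . \]
Conjugation multiplies $a_z$ by $e^{i\theta\varpi(x-z)}$ and leaves $G$ unchanged, and $A$ has degree four in the fields. The function is therefore entire, of exponential type at most $4\|\varpi\|_\infty\le CM^{-1/2}$. By \eqref{eq:X} and Hardy's inequality, $|\nabla\varpi(x-\cdot)|^2\le CM^{-1}(-\Delta)$. So for real $\theta$ the function is bounded by $C(1+\theta^2/M)\|A_0^{1/2}\eta'\|\|A_0^{1/2}\eta\|$. Multiply it by $M\theta^{-2}\sin^2(\theta/\sqrt M)$ and apply Bernstein's inequality at $\theta=0$. This gives
\[ \|A_0^{-1/2}[\cW_x,A_G]A_0^{-1/2}\|\le CM^{-1/2}. \]
With $\eta_1=G\eta$ and $\eta_2=\sqrt{\beta M}\,\cW_xG\eta$, we conclude that
\begin{align*}
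\re\la w^2\eta,A\eta\ra&=\re\la\eta_1,A_G\eta_1\ra+\re\la\eta_2,A_G\eta_2\ra+\sqrt{\beta M}\,\re\la\eta_2,[\cW_x,A_G]\eta_1\ra\\
&\ge(c-C\sqrt\beta)\big(\|A_0^{1/2}\eta_1\|^2+\|A_0^{1/2}\eta_2\|^2\big).
\end{align*}
For small $\beta_0$ this implies \eqref{eq:acc2}, and the proof of Theorem \ref{thm:L} is complete.

\appendix

\section{Properties of the Gross-Pitaevskii solution}\label{app:GP}

\begin{proof}[Proof of Proposition \ref{prop:GP}]
Global well-posedness and scattering in $H^1$ are due to \cite{GV}. We recall why the constants are uniform. Conservation of mass and energy bounds $\ph_t$ in $L^\infty_tH^1$. The interaction Morawetz inequality of \cite{CKSTT} states that $\|\ph_t\|_{L^4_tL^4}^4\le C\|\ph\|_2^2\sup_t\|\ph_t\|_{\dot H^{1/2}}^2$. Interpolating with $L^\infty_tL^6$ gives $\|\ph_t\|_{L^6_tL^{9/2}}\le C$. For $A=\nabla^j$ or $A=x+2it\nabla$, on any time interval,
\[ \|A(|\ph_t|^2\ph_t)\|_{L^{3/2}_tL^{18/13}}\le C\|\ph_t\|_{L^6_tL^{9/2}}^2\|A\ph_t\|_{L^3_tL^{18/5}}, \]
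and the pair $(3,18/5)$ is admissible. Split $\R$ into a bounded number of intervals on which the $L^6_tL^{9/2}$ norm is small. The Strichartz estimates \cite{KT} then give the bounds in $\mathsf S^j$, and $W^{1,6}\subset L^\infty$ gives the bound in $L^2_tL^\infty$. Finally,
\[ \big|\partial_t\|\ph_t-\ph_t'\|_2\big|\le C\big(\|\ph_t\|_\infty^2+\|\ph'_t\|_\infty^2\big)\big(\|\ph_t-\ph_t'\|_2+|a_0-a_0'|\big), \]
and Gronwall's lemma gives \eqref{eq:lip}.
\end{proof}

\section{Properties of the kernel $k_t$}\label{app:k}

\begin{proof}[Proof of Lemma \ref{lem:k}]
We take $\kappa$ to be the sum of $\|\ph_t\|_\infty$ and of the finitely many functions that are shown below to be bounded in $L^2_t$.

(i) In both cases (A) and (B), Proposition \ref{prop:GP} gives, for $j=0,1,2$,
\begin{equation}\label{eq:uF}
\|u\|_{\mathsf S^{j+1}}+\|\nabla^ju\|_{L^2_tL^\infty}+\|\nabla^jF\|_{L^8_tL^2}\le CP^j .
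\end{equation}
Also $\|u\|_\infty^2\le C\|u\|_{H^1}\|u\|_{H^2}$. Since $\int U_N=8\pi a_0$ and $\int|x|U_N\le C/N$,
\[ \|(U_N*|u|^2-8\pi a_0|u|^2)u\|_2\le C\kappa^2/N . \]
In case (A) we have in addition $\|u-\ph_t\|_2\le C/P$ and $\|F-8\pi a_0|u|^2u\|_2\le C\kappa^2/P$. This proves (i).

(ii) Write $k=k^0+k^1$, with $k^0=-\omega(x-y)u(x)u(y)$. We first collect the properties of $\omega$. It satisfies $2(1-\Delta)\omega=U_N$, and
\[ 0\le\omega\le N(1-f_N)=\frac1{8\pi|x|}*U_N\le N,\qquad|\nabla\omega|\le C|x|^{-2}*U_N . \]
Hence $\|\nabla\omega\|_2^2\le\int\omega U_N\le CN$. By Young's inequality, $\omega$ and $\nabla\omega$ are bounded in $L^1\cap L^{4/3}$, and $N(1-f_N)-\omega$ is bounded in $W^{1,\infty}$. With $Y_1=e^{-|x|}/(8\pi|x|)$ we have $x_j\omega=(x_jY_1)*U_N+Y_1*(x_jU_N)$. Since $\nabla^2(x_jY_1)\in L^{4/3}$ and $\|x_jU_N\|_{4/3}\le C$, elliptic regularity gives $\||x|\nabla^2\omega\|_{4/3}\le C$.

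By \eqref{eq:k}, $k^1$ vanishes at $t=0$ and solves $(i\partial_t+\Delta_x+\Delta_y)k^1=\mathsf e$, where
\[ \mathsf e=\omega\,(2u\otimes u+F\otimes u+u\otimes F)+2\nabla\omega\cdot(\nabla_x-\nabla_y)(u\otimes u). \]
Let $z=(x+y)/2$ and $\nabla_+=\nabla_x+\nabla_y$. By \eqref{eq:uF}, uniformly in $r$,
\[ \|\nabla^j(F\otimes u)\|_{L^{8/5}_tL^2_z}\le CP^j\quad(j\le2),\qquad\|\nabla^j(u\otimes u)\|_{L^{8/5}_tL^2_z}\le CP^{(j-1)_+}\quad(j\le3). \]
For the second bound, interpolate between $L^2_tL^2_z$ (factors in $L^\infty_tL^2$ and $L^2_tL^\infty$) and $L^{4/3}_tL^2_z$ (both factors in $L^{8/3}_tL^4$). The derivative $\nabla_+$ does not act on $\omega$. The function $(\nabla_x-\nabla_y)(u\otimes u)$ and its $\nabla_+$ derivative vanish at $r=0$, which supplies the factor $|r|$ needed for $\nabla^2\omega$. By Minkowski's inequality, the functions
\[ \mathsf e,\qquad P^{-1}\nabla\mathsf e,\qquad P^{-2}\nabla_+\nabla\mathsf e \]
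are therefore bounded in $L^{8/5}_tL^{4/3}_rL^2_z$.

The free two-particle evolution obeys the homogeneous Strichartz estimates \cite{KT} in the variable $x$, with values in $L^2_y$, and in the variable $r$, with values in $L^2_z$. Combine these with the dual estimate for the admissible pair $(8/3,4)$ in $r$. The Christ-Kiselev lemma \cite{CK} allows us to restrict the time integral to $[0,t]$, since $8/5<2$. It follows that
\begin{equation}\label{eq:k1}
k^1,\ P^{-1}\nabla k^1,\ P^{-2}\nabla_+\nabla k^1\quad\text{are bounded in}\quad L^\infty_tL^2_{x,y}\cap L^2_tL^6_xL^2_y\cap L^2_tL^6_rL^2_z .
\end{equation}
The same holds with $x$ and $y$ exchanged. Define
\[ \sigma(x)=|u(x)|+P^{-1}|\nabla u(x)|+\|k^1_x\|_2+P^{-1}\|(\nabla k^1)_x\|_2 . \]
Then $\|\sigma\|_2\le C$. For any kernel $h$, the gradient of $x\mapsto\|h_x\|_2$ is bounded by $\|(\nabla_+h)_x\|_2$. Use \eqref{eq:k1} with the inequalities $\|g\|_\infty^2\le C\|g\|_6\|\nabla g\|_6$ and $\|g\|_6\le C\|\nabla g\|_2$. This shows that $P^{-1/2}\|\sigma\|_\infty$ is bounded in $L^2_t$, and that $\sup_{t,x}\|k^1_x\|_2\le CP^{3/2}$.

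We now verify the bounds of (ii) for $h=k$. For $k^1$ they follow from the above. For $k^0$, Hardy's inequality gives
\[ \|\omega(x-\cdot)g\|_2\le C\|\nabla g\|_2,\qquad\int|\nabla\omega(x-\cdot)||g||g'|\le C\|\nabla g\|_2\|\nabla g'\|_2 . \]
The first inequality yields $\|k^0_x\|_2\le C|u(x)|$. It also shows that the terms of $\nabla k^0$ containing $\nabla u$ have bounded Hilbert-Schmidt norm, and $L^2$ norm at most $CP\sigma(x)$ at fixed $x$. The term containing $\nabla\omega$ has operator norm at most $\|\nabla\omega\|_1\|u\|_\infty^2\le CP$. By the second inequality,
\[ [\nabla\omega(x-\cdot)u]\le E^{-1/2}\|\nabla\omega\|_2\|u\|_\infty+C\le C . \]
This proves the bounds for $k$. They imply $\|kg\|_2+\|\bar kg\|_2\le CP[g]$ for all $g$, because $(P^2-\Delta)^{-1/2}$ has a positive kernel.

Every term in the series for $p$ and $s-k$ has at least two factors. A derivative in the first variable is estimated by the operator norm of $\nabla k$. For a derivative in the second variable, we apply the inequality just obtained to the last two factors. For $h=p$ or $h=s-k$, this gives
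\[ \|h_x\|_2\le C\|k_x\|_2,\qquad\|(\nabla h)_x\|_2\le CP\sigma(x). \]
The terms of the symmetric kernel $s-k$ have at least three factors, so also
\begin{equation}\label{eq:sk}
|(s-k)(x,y)|\le C\|k_x\|_2\|k_y\|_2,\qquad|\nabla(s-k)(x,y)|\le CP\sigma(x)\sigma(y).
\end{equation}
Finally, $k^0$, $k^1$ and $s-k$ contribute to $\int V_N|s|^2$ at most $CN\|u\|_4^4$, $C\|V\|_{3/2}\|\nabla k^1\|_2^2$ and $CP^3/N$, respectively. Each of these is at most $CE$, which proves (ii).

(iii) We have $\zeta=(s-k)+k^1+(N(1-f_N)-\omega)\,u\otimes u$. The first term is handled by \eqref{eq:sk}, and the last by the $W^{1,\infty}$ bound above. For the middle term, \eqref{eq:k1} gives
\[ \sup_r\|k^1\|_{L^2_z}^2\le C\|k^1\|_{L^6_rL^2_z}\|\nabla k^1\|_{L^6_rL^2_z}\le CP\kappa^2,\qquad\int\upsilon|\nabla k^1|^2\le CP^2\kappa^2\|\upsilon\|_{3/2}.\qedhere \]
\end{proof}

\section{Fluctuations of $N$-particle states}\label{app:N}

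\begin{proof}[Proof of Lemma \ref{lem:transfer}]
Let $U=T(k)$ or $U=W(\sqrt N(u-\ph))$. The explicit action of $U$ on the fields and \eqref{eq:a} give $\|(\cN+m)U^{\pm1}(\cN+m)^{-1}\|\le C$. By interpolation and duality,
\[ \|(\cN+m)^{-3/4}U\eta\|\simeq\|(\cN+m)^{-3/4}\eta\| . \]
So we may assume that $k=0$ and $u=\ph$. Then
\[ W(\sqrt N\ph)\,\cN\,W(\sqrt N\ph)^*=\cN_++\cN_0,\qquad\cN_0=(a^*(\ph)-\sqrt N)(a(\ph)-\sqrt N), \]
and $\cN_0$ acts only on the mode $\ph$. On the subspace of $\cF_N$ where $\cN_+=n$, this mode is in the number state $|l\ra$, with $l=N-n$. It therefore suffices to show that
\begin{equation}\label{eq:osc}
\la l|(\cN_0+n+m)^{-3/2}|l\ra\simeq N^{-1/2}(n+m)^{-1}.
\end{equation}
For $b>0$ put $\theta=1-e^{-b}$. Normal ordering gives
\[ e^{-b\cN_0}=e^{-\theta N}e^{\theta\sqrt Na^*(\ph)}(1-\theta)^{a^*(\ph)a(\ph)}e^{\theta\sqrt Na(\ph)}, \]
and hence
\[ \la l|e^{-b\cN_0}|l\ra=\sum_{j=0}^l\binom lj\theta^j(1-\theta)^{l-j}\;e^{-\theta N}\frac{(\theta N)^j}{j!}. \]
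This is a binomial average of Poisson probabilities, each of which is at most $C(\theta N)^{-1/2}$. Inserting this into $x^{-3/2}=c\int_0^\infty b^{1/2}e^{-bx}db$ gives the upper bound in \eqref{eq:osc}.

For the lower bound take $b=1/(n+m)$, so that $\theta\simeq b$ and $\theta N\ge c$. The binomial law has mean within $1$ of $\theta N$ and variance at most $\theta N$. It thus gives probability at least $3/4$ to the set $|j-\theta N|\le1+2\sqrt{\theta N}$. By Stirling's formula, the Poisson probabilities on this set are at least $c(\theta N)^{-1/2}$. Since $x^{-3/2}\ge b^{3/2}e^{-bx}$, the left side of \eqref{eq:osc} is at least $cb^{3/2}(bN)^{-1/2}$, as required.
\end{proof}

\end{document}
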